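\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\title[Bogomolov--Sommese vanishing in large characteristic]{Bogomolov--Sommese vanishing for big divisors in arbitrary dimension and large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
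\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{cl}{Claim}

\begin{document}

\begin{abstract}
We prove that, in characteristic large compared with the dimension, a log smooth projective pair is of log general type as soon as one of its sheaves of logarithmic forms contains a big invertible sheaf. The same holds for logarithmic tensors of any fixed degree. This carries Kawakami's Bogomolov--Sommese vanishing theorem from surfaces to all dimensions, and it is a positive characteristic version of a theorem of Campana and P\u{a}un. We deduce Mumford vanishing in large characteristic for log canonical varieties of any dimension whose canonical divisor is not big. Neither resolution of singularities nor the minimal model program in positive characteristic is assumed.
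\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Over the complex numbers, an invertible sheaf of differential forms cannot be very positive. The Bogomolov--Sommese vanishing theorem (\cite{Bog}, \cite[Corollary 6.9]{EV}) bounds the Iitaka dimension of an invertible subsheaf of $\Omega_X^j(\log B)$ by $j$. For big subsheaves, Campana and P\u{a}un found a statement that applies to all tensors.

\begin{thm}[\textup{\cite[Theorem 7.11]{CP}}]\label{thm:CP}
Let $(X,B)$ be a log smooth projective pair over a field of characteristic zero, with $B$ reduced. If a tensor power of $\Omega_X(\log B)$ contains a big invertible sheaf, then $K_X+B$ is big.
\end{thm}

Both theorems fail in characteristic $p>0$. The surfaces of Raynaud \cite{Ray} and the surface pairs of Langer \cite{Lan} carry big invertible sheaves of logarithmic one-forms in every characteristic. Koll\'ar \cite{Kol} found big invertible sheaves of forms on resolutions of Fano varieties, and used them to prove that many hypersurfaces are not rational. In each of these examples, however, either the pair is of log general type or $p$ is small compared with the dimension.

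Kawakami \cite[Theorem 1.2]{Kaw} proved that on surfaces there are no other counterexamples: in large characteristic, Bogomolov--Sommese vanishing holds on every log canonical (lc) surface pair with reduced boundary that is not of log general type. His argument uses the minimal model program, the classification of lc surface singularities, and the liftability of klt del Pezzo and K3 surfaces. In higher dimension, there are results under Frobenius splitting hypotheses, due to Kawakami \cite{Kaw1} for globally $F$-regular threefolds and to Jovinelly--Lehmann--Riedl \cite{JLR} for globally $F$-split varieties. We show that the surface phenomenon persists in every dimension, with no splitting or lifting hypothesis.

\begin{thm}\label{thm:BSV}
For every $n\in\Z_{>0}$, there is an integer $p_0(n)$ such that the following holds. Let $(X,B)$ be an $n$-dimensional log smooth projective pair, with $B$ reduced, over an algebraically closed field of characteristic $p>p_0(n)$. If $\kappa(X,K_X+B)<n$, then
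\[
H^0(X,\Omega_X^j(\log B)\otimes\sO_X(-L))=0
\]
for every $j$ and every big divisor $L$ on $X$.
\end{thm}

For $j=n-1$, this is the full statement of Bogomolov--Sommese vanishing. For smaller $j$, bigness cannot be weakened to $\kappa(X,L)>j$ in general, and $p_0(n)$ must tend to infinity with $n$ (Section \ref{sec:examples}). Our proof gives no explicit value for $p_0(n)$.

Theorem \ref{thm:BSV} is a special case of a result on tensors and lc pairs. Let $L$ be a $\Q$-Cartier $\Z$-divisor on a normal variety $X$, and let $\tau$ be a global section of $(\Omega_X^{[1]}(\log B)^{\otimes m}\otimes\sO_X(-L))^{**}$. We say that $\tau$ \emph{extends logarithmically} if, for every birational morphism $\pi\colon Y\to X$ from a normal variety and every prime divisor $E$ on $Y$, the tensor $\tau$ is a section of $\Omega_Y(\log E)^{\otimes m}\otimes\sO_Y(-\lceil\pi^*L\rceil)$ at the generic point of $E$. This is automatic if $(X,B)$ is log smooth.

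\begin{thm}\label{thm:main}
For all $n,m\in\Z_{>0}$, there is an integer $p_0(n,m)$ such that the following holds. Let $(X,\Delta)$ be an $n$-dimensional lc projective pair over an algebraically closed field of characteristic $p>p_0(n,m)$. Let $B\leq\Delta$ be a reduced divisor and $L$ a $\Q$-Cartier $\Z$-divisor. Assume that
\begin{enumerate}
\item[\textup{(1)}] $(\Omega_X^{[1]}(\log B)^{\otimes m}\otimes\sO_X(-L))^{**}$ has a non-zero global section that extends logarithmically, and
\item[\textup{(2)}] $L+\lambda(K_X+B)$ is big for some $\lambda\in\Q_{\geq0}$.
\end{enumerate}
Then $K_X+B$ is big.
\end{thm}

For one-forms on lc surfaces with $p>5$, the extension property always holds \cite[Proposition 4.8]{Kaw}. We do not study this local question in higher dimension. Since $\lambda$ is arbitrary, it can be bypassed in the following case, which includes klt Calabi--Yau varieties admitting a log resolution.

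\begin{cor}\label{cor:dlt}
Let $(X,B)$ be an $n$-dimensional projective pair, with $B$ reduced, over an algebraically closed field of characteristic $p>p_0(n,m)$. Assume that $(X,B)$ has a log resolution whose exceptional divisors have positive log discrepancy, and that $K_X+B$ is pseudo-effective but not big. Then
\[
H^0(X,(\Omega_X^{[1]}(\log B)^{\otimes m}\otimes\sO_X(-L))^{**})=0
\]
for every big $\Z$-divisor $L$.
\end{cor}

Our main application is the vanishing theorem of Mumford \cite{Mum} in large characteristic.

\begin{thm}\label{thm:Mumford}
Let $X$ be a normal projective variety of dimension $n\geq2$ over an algebraically closed field of characteristic $p>p_0(n,1)$, with $\kappa(X,K_X)<n$. Assume that
\begin{enumerate}
\item[\textup{(1)}] $(X,\Delta)$ is lc for some $\Delta$, or
\item[\textup{(2)}] $X$ has a log resolution.
\end{enumerate}
Then $H^1(X,\sO_X(-A))=0$ for every nef and big $\Q$-Cartier $\Z$-divisor $A$.
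\end{thm}

In particular, this holds on all varieties of Fano type or Calabi--Yau type. For surfaces, compare \cite[Theorem 1.4]{Kaw}. For threefolds, Kawakami--Tanaka \cite{KT} obtained vanishing theorems of Mumford type with explicit bounds on $p$, and Jiang \cite{Jiang} proved Kawamata--Viehweg vanishing on threefolds of Fano type in large characteristic.

We prove Theorem \ref{thm:main} by reduction to Theorem \ref{thm:CP}. For a bounded family of varieties, passing from large characteristic to characteristic zero is a familiar method (see \cite{CTW} and \cite{Kaw}). Our pairs are not bounded, even birationally, and the main task is to find a bounded part of them. From a sequence of counterexamples with $p\to\infty$, we construct big divisors $M=aL+b(K_X+B)$ that have bounded Seshadri constants and dominate large multiples of $K_X+B$. Such divisors induce separable fibrations with log birationally bounded fibers (Proposition \ref{prop:fibration} and Lemma \ref{lem:logbounded}). The generic fibers then have a limit in characteristic zero. Weak positivity shows that this limit is not of log general type (Proposition \ref{prop:notbig}), whereas Theorem \ref{thm:CP} shows that it is.

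In characteristic zero, the idea that small Seshadri constants come from fibrations is due to Nakamaye \cite{Nak} and Hwang--Keum \cite{HK}, and rests on the differentiation argument of Ein--K\"uchle--Lazarsfeld \cite{EKL}. That argument needs generic smoothness, which we obtain from a degree bound proved with the Frobenius trace. Our treatment of the boundary is inspired by Hacon--McKernan--Xu \cite{HMX13}.

\begin{notation}
Unless another field is specified, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$. A \emph{pair} $(X,\Delta)$ has $X$ normal, $\Delta$ an effective $\Q$-divisor, and $K_X+\Delta$ $\Q$-Cartier. Singularities of pairs are defined as in \cite{KM}, using all normal birational models. Log resolutions are projective. Let $X$ be a normal projective variety.
\begin{itemize}
\item For a $\Z$-divisor $N$, we regard $H^0(N)\coloneqq H^0(X,\sO_X(N))$ as a subspace of $k(X)$. The \emph{polar divisor} of a finite-dimensional subspace $V\subset k(X)$ containing $1$ is the smallest $N$ with $V\subset H^0(N)$.
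\item A $\Q$-divisor $N$, not necessarily $\Q$-Cartier, is \emph{big} if $\kappa(X,N)=\dim X$, or equivalently if it is $\Q$-linearly equivalent to the sum of an ample and an effective $\Q$-divisor. It is \emph{pseudo-effective} if its sum with every ample $\Q$-divisor is big. In a finite-dimensional space of divisors, the first condition is open and the second is closed.
\item $N\preceq N'$ means that $N'-N$ is pseudo-effective.
\item $\Omega_X^{[1]}(\log B)$ is the reflexive extension of $\Omega_X(\log B)$ from the log smooth locus, and $T_X(-\log B)$ is its dual. We write $\det\sF$ for the determinant divisor class of a torsion-free sheaf $\sF$.
\end{itemize}
\end{notation}

\section{Preliminaries}

\subsection{Seshadri constants of Weil divisors}
In this subsection and the next, $X$ is a normal projective variety of dimension $n$.

\begin{defn}
For a big $\Z$-divisor $N$ on $X$, let $\eps(N)$ be the supremum of the numbers $s/m$ such that $H^0(mN)$ separates $s$-jets at a general point of $X$.
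\end{defn}

We have $0<\eps(N)<\infty$. By multiplying sections, we see that $\eps(mN)=m\eps(N)$, and that $\eps(N+N')\geq\eps(N)$ if $N'$ is big.

\begin{lem}\label{lem:jets}
Let $N$ be a big $\Z$-divisor, $\sF\subset T_X$ a saturated subsheaf, and $\eps$ a rational number with $0<\eps<\eps(N)$. Then
\[
N+\frac{\eps}{2(n+1)}(K_X-\det\sF)
\]
is pseudo-effective. In particular, $N+\frac{\eps}{n+1}K_X$ is pseudo-effective.
\end{lem}
\begin{proof}
Let $X^\circ$ be the open set where $X$ is smooth and $\sF$ is a subbundle. Its complement has codimension at least two. Let $I$ be the ideal of the diagonal of $X^\circ\times X^\circ$, and let $\fn\subset I$ be the preimage of the annihilator $\sF^\perp\subset\Omega_{X^\circ}=I/I^2$. For sufficiently divisible $m$, put $l=\eps m/2$ and
\[
\mathcal P_m\coloneqq\pr_{1*}(\pr_2^*\sO_X(mN)\otimes\sO/\fn^l).
\]
Locally, $I$ has a regular system of generators $(\xi,\eta)$ such that the $\eta_j$ give a frame of $\sF^\perp$. Then $\fn=(\eta)+(\xi)^2$, and $\sO/\fn^l$ has as a basis the monomials $\xi^a\eta^b$ with $|a|+2|b|<2l$. Thus $\mathcal P_m$ has a filtration with quotients $\Sym^{j}\sF^*\otimes\Sym^{j'}\sF^\perp\otimes\sO_X(mN)$ for $j+2j'<2l$. Computing the barycenter of the simplex $|a|+2|b|\leq 2l$, we find
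\[
\frac{\det\mathcal P_m}{m\operatorname{rank}\mathcal P_m}=N+\Bigl(\frac{\eps}{n+1}+o(1)\Bigr)\det\sF^*+\Bigl(\frac{\eps}{2(n+1)}+o(1)\Bigr)\det\sF^\perp.
\]
Since $I^{2l}\subset\fn^l$, the space $H^0(mN)$ generates $\mathcal P_m$ generically, so $\det\mathcal P_m$ is effective. We let $m\to\infty$ and use $\det\sF^\perp=K_X+\det\sF$. The last assertion is the case $\sF=T_X$.
\end{proof}

\subsection{The Frobenius trace}
For $q=p^e$ and a $\Z$-divisor $N$, we have the trace map
\[
\Tr\colon F^e_*\sO_X(K_X+qN)\to\sO_X(K_X+N).
\]
In local coordinates, it sends $(t_1\cdots t_n)^{q-1}dt$ to $dt\coloneqq dt_1\wedge\dots\wedge dt_n$ and kills the other forms $t^adt$ with $0\leq a_j<q$. For a reduced divisor $S$, it extends to the sheaves with $K_X+S$ in place of $K_X$, and this extension is surjective where $X$ and $S$ are smooth. The next lemma is a version of a result of Musta\c{t}\u{a}--Schwede \cite{MS}.

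\begin{lem}\label{lem:adjoint}
If $N$ is a big $\Z$-divisor with $\eps(N)>n+1$, then $H^0(K_X+N)$ separates $1$-jets at a general point.
\end{lem}
\begin{proof}
We have $H^0(K_X+jN)\neq0$ for all $j\gg0$. Hence, for $q\gg0$, the space $H^0(K_X+qN)$ separates $(n+1)q$-jets at a general point $x$. Since $\fm_x^{(n+1)q}\subset(\fm_x^2)^{[q]}$, its image under $\Tr$ separates $1$-jets at $x$.
\end{proof}

\begin{lem}\label{lem:separation}
Let $H$ be a base point free Cartier divisor on $X$, and $\fb\subset\sO_X$ an ideal such that $\fb\otimes\sO_X(H)$ is globally generated. Let $(S,K')$ be either $(X,K_X)$, or $(S,K_X+S)$ for a reduced divisor $S$. Let $y_1,\dots,y_l$ be isolated points of $S\cap V(\fb)$ at which $X$ and $S$ are smooth and the morphism given by $|H|$ is quasi-finite. Then the restriction map
\[
H^0(K'+(n+1)H)\to\bigoplus_{j}\sO_{S,y_j}/\fb\sO_{S,y_j},
\]
defined using local trivializations, is surjective.
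\end{lem}
\begin{proof}
Let $\varphi\colon X\to X'$ be the Stein factorization of the morphism given by $|H|$. It is an isomorphism over a neighborhood of each $\varphi(y_j)$, and $\sO_X(H)=\varphi^*\sO_{X'}(1)$ with $\sO_{X'}(1)$ ample. Take $n$ general sections of $\fb\otimes\sO_X(H)$. They generate an ideal $\fa$ on $X'$, and the points $\varphi(y_j)$ are isolated in $\varphi(S)\cap V(\fa)$. Put $\sG=\varphi_*\sO_X(K')$ and $\sG'=\sG|_{\varphi(S)}$.

The graded module $\bigoplus_a(\fa^a\sG')(a)$ is finitely generated over a polynomial algebra in $n$ variables over $\sO_{X'}$. It defines a coherent sheaf $\mathcal M$ on $X'\times\PP^{n-1}$ with $R\pr_{1*}\mathcal M(0,a)=(\fa^a\sG')(a)$ for $a\gg0$. Serre vanishing for $\sO(1,n)$ gives $H^1(X',(\fa^{nq}\sG')((n+1)q))=0$ for $q\gg0$. Together with Serre vanishing on $X'$, this shows that both maps
\[
H^0(\sG((n+1)q))\to H^0(\sG'((n+1)q))\to\bigoplus_j(\sG'/\fa^{nq}\sG')_{\varphi(y_j)}
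\]
are surjective for $q\gg0$. The first space is $H^0(K'+q(n+1)H)$. As $\fa$ has $n$ local generators, $\fa^{nq}\subset\fa^{[q]}$. At $y_j$, the trace is surjective, and it maps the submodule defined by $\fa^{[q]}+I_S$ into the one defined by $\fa+I_S$. The assertion follows.
\end{proof}

We will also use the case $S=X$ for a subsystem of a complete linear system $|N|$ with base points, when the $y_j$ are not base points of $|N|$. It then holds with $N$ in place of $H$, as one sees by passing to the normalized graph of $|N|$.

\subsection{Positivity of relative log canonical divisors}
The following statement is a form of the positivity theorems of Patakfalvi \cite{Pat} and Ejiri \cite{Eji}. We recall the argument, since we make no assumption on the total space other than normality.

\begin{lem}\label{lem:WP}
Let $g\colon\sX\to Z$ be a surjective morphism of normal projective varieties whose generic fiber $G$ is geometrically integral. Let $\Theta$ be an effective $\Q$-divisor whose components dominate $Z$. Assume that $(G,\Theta_G)$ is geometrically strongly $F$-regular, and that $K_G+\Theta_G$ is ample with Cartier index prime to $p$. Let $Z^\circ$ be the largest smooth open subset of $Z$ over which $g$ is flat, and put $\Lambda=K_{\sX}-g^*K_Z+\Theta$ on $g^{-1}(Z^\circ)$.

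Then, for every ample $\Q$-divisor $A$ on $Z$ and all sufficiently large and divisible $j$, the sections of $j(\Lambda+g^*A)$ over $g^{-1}(Z^\circ)$ span $H^0(G,j(K_G+\Theta_G))$ over $k(Z)$.
\end{lem}
\begin{proof}
Choose a large integer $m$, prime to $p$, such that $m\Lambda|_G$ is very ample with section ring generated in degree one. Put $\sE_j=g_*\sO(jm\Lambda)$ on $Z^\circ$. Take $q=p^e>1$ with $q\equiv1\bmod m$, and put $a=((m-1)q+1)/m<q$.

Let $U$ be the smooth locus of $g^{-1}(Z^\circ)$. The morphism $U\to Z^\circ$ is flat and Gorenstein, so $\omega_{U/Z^\circ}$ commutes with base change by $F^e_{Z^\circ}$. We twist the trace of the relative Frobenius morphism of $U/Z^\circ$ by $m\Lambda-K_{U/Z^\circ}$. Since
\[
K_{U/Z^\circ}+q(m\Lambda-K_{U/Z^\circ})=am\Lambda+(q-1)\Theta,
\]
flat base change gives a map $\sE_a\to F^{e*}\sE_1$. On the geometric generic fiber, this is the usual trace map of the pair on global sections. It is surjective there because $m$ is large \cite[Corollary 2.23]{Pat}. We obtain a generically surjective map $\sE_1^{\otimes a}\to F^{e*}\sE_1$, and by iteration generically surjective maps $\sE_1^{\otimes a^l}\to F^{le*}\sE_1$.

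Fix $t$ such that $tA$ is Cartier and $\sE_1(tA)$ is generically generated by global sections. The same then holds for $(F^{le*}\sE_1)(ta^lA)$. The $q^l$-th power map $F^{le*}\sE_1\to\sE_{q^l}$ shows that the sections of $mq^l\Lambda+ta^lg^*A$ have no common zero on $G$. Choose $l$ with $ta^l<mq^l$. The section ring of $mq^l\Lambda|_G$ is a finite module over the $k(Z)$-algebra generated by these sections. Each of its finitely many generators extends to $g^{-1}(Z^\circ)$ after twisting by a multiple of $g^*A$, and the assertion follows.
\end{proof}

\subsection{Passage to characteristic zero}
We fix a non-principal ultrafilter on $\Z_{>0}$. A statement holds for \emph{almost all} $i$ if it holds on a member of the ultrafilter. Let $k_i$ be fields whose characteristics tend to infinity. Their ultraproduct $\KK$ is a field of characteristic zero.

A finite collection of varieties, morphisms, divisors, and sections over $\KK$ is defined over a finitely generated subring $R\subset\KK$. The inclusion is induced by homomorphisms $R\to k_i$, and a given non-zero element of $R$ has non-zero image for almost all $i$. Thus an object $W$ over $\KK$ has \emph{specializations} $W_i$ over $k_i$. Any property of geometric fibers that holds over a dense open subset of $\Spec R$ holds for almost all $W_i$. Moreover, almost all specializations of an integral scheme are integral \cite[Section 2]{vdDS}.

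Conversely, suppose that the $k_i$ are infinite. Geometrically integral subvarieties of $\PP^\nu_{k_i}$ of bounded degree are cut out set-theoretically by forms of bounded degree. Hence they are the specializations of a geometrically integral subvariety of $\PP^\nu_\KK$.

Besides Theorem \ref{thm:CP}, we use the following results.

\begin{thm}\label{thm:char0}
Let $(W,\Theta)$ be a geometrically connected log smooth projective pair over $\KK$ such that $K_W+\Theta$ is big.
\begin{enumerate}
\item[\textup{(1)}] If $\Theta$ is reduced, then $|m_0(K_W+\Theta)|$ is birational for an integer $m_0$ depending only on $\dim W$.
\item[\textup{(2)}] If $\lfloor\Theta\rfloor=0$, then $(W,\Theta)$ has a klt log canonical model, and almost all specializations of this model are geometrically strongly $F$-regular.
\end{enumerate}
\end{thm}
\begin{proof}
Assertion (1) is \cite[Theorem 1.3]{HMX14}. In (2), the model exists by \cite{BCHM}. Strong $F$-regularity holds at the closed points of a dense open subset of $\Spec R$ by \cite{Tak}, and at its other points of positive characteristic by openness in proper families \cite{PSZ}.
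\end{proof}

\begin{thm}[\textup{\cite[Theorem 4.2]{Kem}, \cite[Proposition 1.12]{RR}}]\label{thm:Kempf}
Let $V$ be a finite-dimensional vector space over a field of characteristic zero, and let $0\neq\tau\in V^{\otimes m}$ with $m>0$. There is a grading $V=\bigoplus_{a\in\Z}V_a$ with the following property. If $\tau_0\in(V^{\otimes m})_c$ is the non-zero component of $\tau$ of lowest degree, then there are integers $e,l>0$ and a homogeneous polynomial $Q$ of degree $e$ on $(V^{\otimes m})_c$ such that $Q(\tau_0)\neq0$ and
\[
Q(g\sigma)=\prod_a\det(g_a)^{la}\,Q(\sigma)\quad\text{for all }g=(g_a)\in\prod_a\mathrm{GL}(V_a).
\]
\end{thm}

The grading is that of an optimal destabilizing one-parameter subgroup of $\mathrm{GL}(V)$. In a graded basis, we may take $Q$ with integer coefficients, and then the identity holds over $\Z$. Since $Q(g\tau_0)$ is a polynomial in $g$, only degrees $a\geq0$ occur. Taking for $g$ a scalar, we see that $l\sum_aa\dim V_a=me$.

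\section{Fibrations with bounded fibers}\label{sec:fibration}
Throughout this section, we work in the following setting.

\begin{setting}\label{setting}
For each $i\in\Z_{>0}$, let $X_i$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic $p_i$, where $p_i\to\infty$. Let $B_i$ be a reduced divisor, put $D_i=K_{X_i}+B_i$, and let $M_i$ be a big $\Z$-divisor. We assume that
\begin{enumerate}
\item $\eps(M_i)\geq1$, and the numbers $\eps(M_i)$ are bounded;
\item for every integer $J\geq0$, the divisor $M_i-JD_i$ is big for almost all $i$.
\end{enumerate}
\end{setting}

We usually omit the index $i$, and every assertion is meant for almost all $i$. The word \emph{fixed} means independent of $i$. A bounded integer takes a fixed value for almost all $i$. We put $K=k(X)$.

A $\Z$-divisor $N$ is called \emph{bounded} if $N\preceq mM$ for a fixed $m$. For example, $D$ and $K_X$ are bounded. An element of $K$ is called \emph{bounded} if it is a quotient of two elements of $H^0(N)$ for a bounded $N$, or equivalently if it lies in $H^0(N')$ for a bounded effective $N'$. These notions, and Setting \ref{setting}, are preserved when $M$ is replaced by a divisor linearly equivalent to a fixed positive multiple of $M$.

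\begin{lem}\label{lem:normalize}
If $N$ is bounded, then $H^0(mM-N)\neq0$ for a fixed $m$. After a replacement of $M$ as above, we have $M\geq0$ and $M\geq K_X$ for a suitable canonical divisor, and $|M|$ is birational.
\end{lem}
\begin{proof}
For a fixed large $m$, we have $\eps(mM-N-K_X)>n+1$. By Lemma \ref{lem:adjoint}, $H^0(mM-N)$ separates $1$-jets at a general point. We may therefore assume that $M\geq0$, that $M\geq K_X$, and that $|M|$ defines a generically finite separable map. The points of a general fiber of this map are isolated base points of a subsystem. By Lemma \ref{lem:separation}, they are separated by $H^0(K_X+(n+1)M)$. Hence $|(n+2)M|$ is birational.
\end{proof}

From now on, $M$ is as in Lemma \ref{lem:normalize}. We put $V_m=H^0(mM)$, so that $1\in V_1\subset V_2\subset\cdots$. We choose a smooth dense open set $U\subset X$, disjoint from the supports of $M$ and $K_X$, on which $V_1$ defines an embedding.

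\subsection{Construction of the fibration}

\begin{prop}\label{prop:fibration}
After replacing $M$ by a fixed multiple, there is a subfield $k\subset K_0\subset K$ such that $K/K_0$ is a regular extension of transcendence degree $d\geq1$, with the following properties. Let $G_x\subset U$ denote the fiber through a general point $x$ of the corresponding rational map, and put
\[
\rho(N)\coloneqq\dim_{K_0}\bigl(K_0\cdot H^0(N)\bigr).
\]
\begin{enumerate}
\item[\textup{(1)}] The degree of $G_x$ with respect to $V_1$ is bounded, and $\rho(N)$ is bounded for every bounded divisor $N$.
\item[\textup{(2)}] For every fixed $l>0$, the variety $G_x$ is an irreducible component of the common zero locus of the elements of $V_1$ that vanish to order at least $l$ along $G_x$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1.} We define $d$. For $s\geq1$, let $V_{m,s}(x)\subset V_m$ be the subspace of functions that vanish to order at least $s$ at $x$. Its codimension is at most $s^n$. Over a dense open set $U^\circ\subset U$, which we shrink when necessary, these spaces form a subbundle of $V_m\otimes\sO_{U^\circ}$. This subbundle defines a closed subscheme $\sB_{m,s}\subset U^\circ\times U$, whose fiber $\sB_{m,s}(x)$ is the zero scheme of $V_{m,s}(x)$.

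For fixed $m$ and $s$, let $d(m,s)$ be the value, for almost all $i$, of the dimension of $\sB_{m,s}(x)$ at a general $x$. It is non-decreasing in $s$ and non-increasing in $m$. After replacing $M$ by a fixed multiple, the number $d\coloneqq\max_sd(m,s)$ does not depend on $m$.

If $d(1,s)=0$, then $V_{n+2}\supset H^0(K_X+(n+1)M)$ surjects onto $\sO_{X,x}/\fm_x^s$ by Lemma \ref{lem:separation}, so $s-1\leq(n+2)\eps(M)$. As $\eps(M)$ is bounded, we get $d\geq1$.

\textbf{Step 2.} Fix $m\geq n+2$ and $s$ with $d(m,s)=d$. Let $C_j$ be the $d$-dimensional components of $\sB_{m,s}(x)$ through $x$, and let $e_j$ be their multiplicities in this scheme. We show that
\begin{equation}\label{eq:degree}
\sum_je_j\deg C_j\leq s^n,
\end{equation}
where degrees are taken with respect to $V_1$.

Since $d(1,s)\leq d$, each $C_j$ is also a component of the larger scheme $\sB_{1,s}(x)$. Take general $h_1,\dots,h_d\in V_1$. They cut out $\deg C_j$ points on $C_j$, and these are isolated base points of the subsystem of $V_1$ spanned by $V_{1,s}(x)$ and $h_1,\dots,h_d$. By Lemma \ref{lem:separation}, $V_m$ surjects onto the direct sum of the local rings of $\sB_{1,s}(x)\cap V(h_1,\dots,h_d)$ at these points. It therefore surjects onto the corresponding sum for $\sB_{m,s}(x)$, whose length is at least $\sum e_j\deg C_j$. The latter surjection kills $V_{m,s}(x)$, and \eqref{eq:degree} follows.

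\textbf{Step 3.} Let $\sZ$ be an irreducible component of $\sB_{m,s}$ of dimension $n+d$ that contains the diagonal, with its reduced structure. We show that both projections of $\sZ$ are separable.

The generic fiber of $\pr_1|_{\sZ}$ is integral, and the diagonal gives it a rational point. Its geometric components are conjugate, so all of them contain this point. Thus every component of a general fiber $\sZ_x$ has dimension $d$ and contains $x$, and the cycle of $\sZ_x$ has degree at most $s^n$ by \eqref{eq:degree}.

Let $R$ be the local ring of $\sZ$ at the generic point of the diagonal. For either projection, $R$ is the local ring of the generic fiber at a rational point, so its multiplicity $e(R)$ can be computed on the geometric generic fiber. The first projection gives $e(R)\leq s^n<p$. If one of the projections were inseparable, then the components of its geometric generic fiber would have multiplicity at least $p$, and we would have $e(R)\geq p$.

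\textbf{Step 4.} We show that, for fixed $l$ and general $(x,y)\in\sZ$,
\begin{equation}\label{eq:diff}
\text{every element of $V_{m,s+l}(x)$ vanishes to order $>l$ along $\sZ_x$ near $y$.}
\end{equation}
Let $\sigma$ be a local section of the bundle with fibers $V_{m,s+l}(x)$, viewed as a function on $U^\circ\times U$. Let $\partial_1,\dots,\partial_n$ be coordinate vector fields on the first factor. For $|a|\leq l$, the function $\partial^a\sigma$ is a section of $V_m\otimes\sO_{U^\circ}$ that vanishes to order at least $s$ along the diagonal. Hence it vanishes on $\sZ$. As $\pr_2|_{\sZ}$ is generically smooth, the $\partial_j$ span the normal space of $\sZ$ at a general point. Since $l<p$, it follows that $\sigma$ vanishes to order $>l$ along $\sZ$ at such a point. This proves \eqref{eq:diff}.

\textbf{Step 5.} Let $\sZ'$ be a second family as in Step 3, defined by fixed integers $m'\geq m$ and $s'$. For general $(x,y)\in\sZ$, the point $y$ is general in $X$, and $V_{m,s+s'}(x)\subset V_{m',s'}(y)$ by \eqref{eq:diff}. Hence $\sZ'_y\subset\sB_{m,s+s'}(x)$. By the maximality of $d$, the variety $\sZ$ is a component of $\sB_{m,s+s'}$. So the set $\sB_{m,s+s'}(x)$ agrees near $y$ with $\sZ_x$, which is smooth at $y$. Every component of $\sZ'_y$ has dimension $d$ and contains $y$. Therefore $\sZ'_y$ is the component of $\sZ_x$ through $y$.

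Taking $\sZ'=\sZ$, we see that a general fiber $\sZ_x$ is integral and that $\sZ_y=\sZ_x$ for general $(x,y)\in\sZ$. Taking $\sZ'$ arbitrary, we then see that $\sZ'_y=\sZ_y$ for general $y$.

Let $f$ be the rational map to the Hilbert scheme of $X$ that sends $x$ to the closure of $\sZ_x$, and let $K_0$ be the function field of its image. As $f$ is constant on $\sZ_x$, the image has dimension at most $n-d$. The universal family over a dense open subset of the image has geometrically integral fibers and dimension at most $n$. Its evaluation map has the rational section $x\mapsto(f(x),x)$, and is therefore birational. Thus $K/K_0$ is regular and $G_x=\sZ_x$.

The degree of $G_x$ is bounded by \eqref{eq:degree}. The number $\rho(m'M)$ is the dimension of the restriction of $V_{m'}$ to $G_x=\sZ'_x$, so it is at most $(s')^n$. By Lemma \ref{lem:normalize}, this proves (1). Assertion (2) follows from \eqref{eq:diff} and $d(1,s+l)\leq d$.
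\end{proof}

\subsection{The base of the fibration}
Put $r=n-d$. We consider normal projective models $Z$ of $K_0$ such that the rational map $f\colon X\dashrightarrow Z$ sends every prime divisor of $X$ onto $Z$ or onto a prime divisor of $Z$. Every model is dominated by such a model, because the restriction of a divisorial valuation is trivial or divisorial. For such $Z$, the pullback $f^*$ is defined on Weil divisors, and it preserves effectivity and linear equivalence.

We choose $x_1,\dots,x_d\in V_1$ that form a separating transcendence basis of $K/K_0$.

\begin{lem}\label{lem:base}
There are a model $Z$ as above and a big base point free Cartier divisor $H$ on $Z$ such that the following hold.
\begin{enumerate}
\item[\textup{(1)}] $K_Z+\delta H$ is big for every fixed $\delta\in\Q_{>0}$.
\item[\textup{(2)}] $f^*H$ is bounded.
\item[\textup{(3)}] $K_0/k$ has a separating transcendence basis $y_1,\dots,y_r$ consisting of bounded functions.
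\end{enumerate}
\end{lem}
\begin{proof}
If $r=0$, then we take $H=0$ and there is nothing to prove. Assume that $r>0$. Choose a $K_0$-basis $v_0=1,v_1,\dots,v_\nu$ of $K_0V_1$ consisting of elements of $V_1$. Here $\nu$ is bounded. Write $v=\sum_jc_j(v)v_j$ for $v\in V_1$, and put $V_Z=\sum_jc_j(V_1)\subset K_0$. Choose $Z$ so that the linear system $V_Z$ is free, and let $H$ be its polar divisor. Then $f^*H$ is the polar divisor of $V_Z$ on $X$.

Fix $l\geq3$ and put $z=f(x)$ for a general $x$. The map $f$ is smooth at $x$, and the functions $v_j|_{G_x}$ are linearly independent. So if $v\in V_1$ vanishes to order at least $l$ along $G_x$, then $c_j(v)\in\fm_z^l$ for all $j$. By Proposition \ref{prop:fibration} (2), the point $z$ is isolated in the common zero locus of these functions $c_j(v)$. Hence $|H|$ is quasi-finite at $z$, and $H^0(K_Z+(r+1)H)$ separates $(l-1)$-jets at $z$ by Lemma \ref{lem:separation}. By Lemma \ref{lem:jets}, the divisor
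\[
K_Z+(r+1)H+\frac{l-2}{r+1}K_Z
\]
is pseudo-effective. Since $l$ is arbitrary, we obtain (1).

To prove (2), let $\eta$ be a rational $r$-form on $Z$ with divisor $K_Z$, and put $\omega=\eta\wedge dx_1\wedge\dots\wedge dx_d$. If $N\geq0$ and $g\in H^0(N)$, then the poles of $dg$ are bounded by $2N$. It follows that
\[
R\coloneqq\divi\omega-f^*K_Z+2dM
\]
is effective. The $K_0$-derivation $\partial_j=\partial/\partial x_j$ is computed by replacing $dx_j$ with $dg$ in $\omega$ and dividing by $\omega$. Therefore it maps $H^0(N)$ into $H^0(2N+R)$.

Let $e=\deg G_x$. A non-zero linear combination of the $v_j|_{G_x}$ vanishes to order at most $e$ at $x$. Since $e<p$, the matrix $(\partial^av_j)_{|a|\leq e,\,j}$ has a non-zero minor $\mu$ of size $\nu+1$. For $v\in V_1$ and $|a|\leq e$, we have $\partial^av\in H^0(2^e(M+R))$ and $\partial^av=\sum_jc_j(v)\partial^av_j$. By Cramer's rule,
\[
\mu V_Z\subset H^0(b(M+R)),\quad\text{where } b=(\nu+1)2^e \text{ is bounded.}
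\]
Using (1) with $\delta=1/(2b)$, we obtain
\[
f^*H\preceq b(M+R)\preceq b(K_X+(2d+1)M)+\tfrac12f^*H,
\]
which proves (2).

Finally, $f^*K_Z$ is bounded because $R\geq0$. So quotients of sections of $K_Z+(r+1)H$ are bounded functions. These sections separate $1$-jets at $z$, and (3) follows.
\end{proof}

We write $(t_1,\dots,t_n)=(y_1,\dots,y_r,x_1,\dots,x_d)$. This is a separating transcendence basis of $K/k$. We choose a bounded effective divisor $N_0$ with $t_j\in H^0(N_0)$ for all $j$.

\begin{lem}\label{lem:growth}
For every bounded divisor $N$, there is a fixed $C$ such that $\rho(qN)\leq Cq^d$ for all powers $q$ of $p$.
\end{lem}
\begin{proof}
Put $N'=N+rN_0$ and take $K_X=\divi(dt)$. Every $g\in K$ can be written uniquely as $\sum_ag_a^qt^a$ with $0\leq a_j<q$, and
\[
g_a\,dt=\Tr\Bigl(g\prod_jt_j^{q-1-a_j}\,dt\Bigr).
\]
If $g\in H^0(qN')$, then $g_a\in H^0(K_X+N'+2nN_0)$. Hence the $K_0^q$-span of $H^0(qN')$ has dimension at most $q^n\rho(K_X+N'+2nN_0)$ over $K_0^q$. The monomials $y^a$ with $0\leq a_j<q$ form a basis of $K_0$ over $K_0^q$. So this span contains $K_0H^0(qN)$, whose dimension over $K_0^q$ is $q^r\rho(qN)$. We conclude by Proposition \ref{prop:fibration} (1).
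\end{proof}

\subsection{The limit of the generic fibers}
In this subsection, $M$ may be replaced by any further fixed multiple, while $K_0$, $Z$, and $H$ are kept. Choose a $K_0$-basis $v_0=1,\dots,v_\nu$ of $K_0V_1$ in $V_1$. It defines a geometrically integral subvariety $G_i\subset\PP^\nu_{K_0}$ with function field $K$. By Lemma \ref{lem:growth}, both $\nu$ and $\deg G_i$ are bounded. Let $\KK$ be the ultraproduct of the fields $K_0$. The $G_i$ are then the specializations of a geometrically integral variety $G\subset\PP^\nu_\KK$ of dimension $d$.

We identify prime divisors on different models of $K$ when they define the same valuation.

\begin{lem}\label{lem:logbounded}
Let $E$ be a bounded effective divisor on $X$. There is a smooth dense open set $G^\circ\subset G$ such that every prime divisor of $G^\circ_i$ is a prime divisor of $X$ not contained in $\Supp E$.
\end{lem}
\begin{proof}
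Call a prime divisor of $G_i$ \emph{bad} if it meets the smooth locus of $G_i$ and is either exceptional over $X$ or a component of $E$. There are finitely many bad divisors. It suffices to bound their total degree, for then they lie in a hypersurface of bounded degree not containing $G_i$.

Let $Y$ be a normal projective model of $K$ with morphisms to $X$ and $Z$, on which $V_1$ is free with polar divisor $H_1$. The bad divisors appear on $Y$. Let $S$ be their sum, and let $H'$ be the sum of $H_1$ and the pullback of $H$. Let $Y^\circ\subset Y$ be the open set where $Y$, $S$, and $Y\to Z$ are smooth and $Y\to Z\times\PP(V_1)$ is an immersion. It contains the generic points of $S$.

Take a general $z\in Z$ and general $h_1,\dots,h_{d-1}\in V_1$, viewed as sections of $H_1$. The scheme
\[
T=Y^\circ\cap S\cap Y_z\cap V(h_1,\dots,h_{d-1})
\]
is finite, and its length is at least the total degree of the bad divisors. We apply Lemma \ref{lem:separation} to $H'$ and to the ideal generated by the $h_j$ and the sections of $H$ vanishing at $z$. It shows that $H^0(Y,K_Y+S+(n+1)H')$ surjects onto $\sO_T$. This map factors through the restriction to the general fiber $Y_z\cap Y^\circ$. Therefore the length of $T$ is at most
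\[
\rho(K_X+E+(n+1)(M+f^*H)),
\]
which is bounded.
\end{proof}

\begin{defn}
A \emph{log model} is a log smooth projective pair $(W,\Sigma)$ over $\KK$, with $\Sigma$ reduced, together with a birational morphism $W\to G$. A component of $\Sigma$ is \emph{interior} if almost all of its specializations are prime divisors of $X$ not contained in $B$. We denote by $\Gamma_W$ the sum of the components of $\Sigma$ that are not interior.

A \emph{toroidal modification} of $(W,\Sigma)$ is a log model obtained by successively blowing up strata and taking the reduced total transform of $\Sigma$.
\end{defn}

\begin{prop}\label{prop:notbig}
Every log model has a toroidal modification $(W,\Sigma)$ such that $K_W+\Gamma_W$ is not big.
\end{prop}
\begin{proof}
Suppose that $K_W+\Gamma_W$ is big for all toroidal modifications.

\textbf{Step 1.} We find a toroidal modification $W'$ and a $\Q$-divisor $0\leq\Theta\leq\Gamma_{W'}$ with smooth support such that $\lfloor\Theta\rfloor=0$ and $K_{W'}+\Theta$ is big.

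Let $m_0$ be as in Theorem \ref{thm:char0} (1). Choose a toroidal modification $(W,\Sigma)$ for which the space of pluricanonical forms $P=H^0(W,m_0(K_W+\Gamma_W))$ has minimal dimension. If $W'$ is a toroidal modification of $W$, then $\Gamma_{W'}$ pushes forward to $\Gamma_W$. By minimality,
\begin{equation}\label{eq:minimal}
H^0(W',m_0(K_{W'}+\Gamma_{W'}))=P.
\end{equation}
Since $P$ is birational, $\dim P^l$ grows like $l^d$. Hence, for some $l$, there is a non-zero $\sigma\in P^l$ that vanishes along $\Sigma$ as a section of $lm_0(K_W+\Sigma)$. With $m=(l+1)m_0$, we have
\[
\sigma P\subset H^0\bigl(W,m(K_W+(1-\tfrac1m)\Sigma)\bigr).
\]
By the proof of \cite[Proposition 2.36]{KM}, there is a toroidal modification $\pi\colon W'\to W$ such that
\[
\pi^*(K_W+(1-\tfrac1m)\Sigma)=K_{W'}+\Theta^+-\Theta^-,
\]
where $\Theta^\pm$ are effective without common components and $\Supp\Theta^+$ is smooth. Put $\Theta=\min\{\Theta^+,\Gamma_{W'}\}$. By \eqref{eq:minimal}, we have $\sigma P\subset H^0(W',m(K_{W'}+\Theta))$, so $K_{W'}+\Theta$ is big.

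\textbf{Step 2.} We show that there is a fixed $c>0$ such that
\begin{equation}\label{eq:lower}
\rho\bigl(j(D-f^*K_Z+f^*A)\bigr)\geq cj^d
\end{equation}
for every ample $\Q$-divisor $A$ on $Z$ and all sufficiently large and divisible $j$. The required divisibility and size of $j$ may depend on $i$ and $A$.

Let $(W^c,\Theta^c)$ be the log canonical model of $(W',\Theta)$. Take a normal projective variety $\sX\to Z$ with generic fiber $W^c_i$. After blowing up centers that do not dominate $Z$, every prime divisor of $X$ that does not dominate $Z$ appears on $\sX$. By the choice of $Z$, the generic point of such a divisor lies over $Z^\circ$. By Theorem \ref{thm:char0} (2), we can apply Lemma \ref{lem:WP} to $\sX$ and the closure of $\Theta^c_i$. The sections in that lemma span a $K_0$-vector space of dimension at least $cj^d$, where $c=(K_{W^c}+\Theta^c)^d/(2\,d!)$.

It remains to see that they are sections of $j(D-f^*K_Z+f^*A)$ on $X$. This is clear along prime divisors that do not dominate $Z$. Let $w$ be a prime divisor of $X$ that dominates $Z$. On a common resolution, the pullback of $K_{W'}+\Theta$ is at least the pullback of $K_{W^c}+\Theta^c$, and this inequality specializes. So our sections restrict to sections of $j(K_{W'_i}+\Theta_i)$. There are three cases.
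\begin{itemize}
\item If $w$ is exceptional over $W'_i$, then the sections are regular pluricanonical forms along $w$, because $(W'_i,\Theta_i)$ is terminal.
\item If $w$ is a divisor of $W'_i$ outside $\Supp\Theta_i$, then they are again regular along $w$.
\item If $w$ is a component of $\Theta_i$, then $w$ is a component of $B$, because $\Theta\leq\Gamma_{W'}$. The sections have poles of order at most $j$ along $w$.
\end{itemize}
This proves \eqref{eq:lower}.

\textbf{Step 3.} By Lemma \ref{lem:base} (2), there is a fixed $m_1$ with $M+f^*H\preceq m_1M$. Let $C$ be the constant of Lemma \ref{lem:growth} for $m_1M$, and fix an integer $J$ with $cJ^d>C$. By Lemma \ref{lem:base} (1), we can choose $A$ so small that $K_Z+\frac1JH-A$ is big. Since $M-JD$ is big, so is
\[
m_1M-J(D-f^*K_Z+f^*A).
\]
By \eqref{eq:lower}, we get $\rho(jm_1M)\geq cJ^dj^d$ for all sufficiently large and divisible $j$. As $M\geq0$, the left-hand side is non-decreasing in $j$. Thus $\rho(qm_1M)>Cq^d$ for $q\gg0$, a contradiction.
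\end{proof}

\section{The Bogomolov--Sommese vanishing theorem}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 0.} Suppose that the theorem fails for some $n$ and $m$. There is then a sequence of counterexamples $(X_i,\Delta_i,B_i,L_i,\lambda_i)$ in characteristics $p_i\to\infty$. Let $\tau_i$ be the section in assumption (1), viewed as an element of $\Omega_{k(X_i)}^{\otimes m}$. We omit the index $i$ as before. The divisor $D=K_X+B$ is not big.

\textbf{Step 1.} We find integers $a>0$ and $b\geq0$, depending on $i$, such that $M=aL+bD$ is as in Setting \ref{setting} and $-L$ is bounded.

Put $J_i=\max\{i,\lambda_i\}$. It suffices to find a combination $M_0$ of this form such that
\begin{equation}\label{eq:M0}
\eps(M_0)\leq2m(n+1),\quad\text{and $M_0-jD$ is big for all rational $j\in[0,J_i]$.}
\end{equation}
Indeed, $M=\lceil1/\eps(M_0)\rceil M_0$ then satisfies Setting \ref{setting}, and $M+L=(M-\lambda D)+(L+\lambda D)$ is big.

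\textbf{Step 1-1.} Assume that $D$ is not pseudo-effective. Then
\[
s_1\coloneqq\sup\{s\in\Q\mid L+sD\text{ is big}\}
\]
satisfies $\lambda<s_1<\infty$. By convexity, $L+sD$ is not pseudo-effective for $s>s_1$. Take $a\gg0$ and $b=\lceil as_1\rceil-1$, and put $M_0=aL+bD$. Since $\lambda\leq(b-J_i)/a\leq b/a<s_1$, the second part of \eqref{eq:M0} holds. Since $(b+2)/a>s_1$, the divisor $M_0+2D$ is not pseudo-effective, and hence neither is $M_0+2K_X$. Lemma \ref{lem:jets} gives $\eps(M_0)\leq2(n+1)$.

\textbf{Step 1-2.} Assume that $D$ is pseudo-effective. Put $M_0=L+bD$ with $b\geq\lambda+J_i$. The second part of \eqref{eq:M0} is clear.

We apply Theorem \ref{thm:Kempf} to $\tau$ over the ultraproduct of the fields $k(X_i)$. For almost all $i$, we get a grading of $\Omega_{k(X)}$ with $Q(\tau_0)\neq0$. Let $\sE_j\subset\Omega_X^{[1]}(\log B)$ be the saturated subsheaf whose generic fiber is the part of degree at least $j$. In codimension one, the $\sE_j$ form a filtration by subbundles, and $\tau$ maps $\sO_X(L)$ to the graded piece of degree $c$ of the induced filtration on the $m$-th tensor power. Applying $Q$, we obtain a non-zero map
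\[
\sO_X(eL)\to\bigotimes_{j\geq0}\det(\sE_j/\sE_{j+1})^{\otimes lj}=\bigotimes_{j\geq1}(\det\sE_j)^{\otimes l}
\]
in codimension one. Thus $L\preceq\frac le\sum_{j\geq1}\det\sE_j$. At most $me/l$ of the sheaves in this sum are non-zero, because their ranks add up to $me/l$.

Let $\sF_j\subset T_X$ be the annihilator of $\sE_j$. It contains the dual of $\Omega_X^{[1]}(\log B)/\sE_j$ as a subsheaf of the same rank, so $\det\sE_j-D\preceq\det\sF_j$. For rational $0<\eps<\eps(M_0)$, Lemma \ref{lem:jets} gives $\det\sE_j\preceq2D+\frac{2(n+1)}{\eps}M_0$. As $D$ and $M_0$ are pseudo-effective, we conclude that
\[
M_0=L+bD\preceq(2m+b)D+\frac{2m(n+1)}{\eps}M_0.
\]
Since $D$ is not big, $\eps\leq2m(n+1)$. This proves \eqref{eq:M0}.

\textbf{Step 2.} We now use the results and notation of Section \ref{sec:fibration}. We show that the coefficients of $\tau$ are bounded.

Write $\tau=\sum_I\tau_I\,dt_{I_1}\otimes\dots\otimes dt_{I_m}$. After multiplying $\tau$ by a rational function and changing $L$ accordingly in its linear equivalence class, one of the $\tau_I$ equals $1$. We take $K_X=\divi(dt)$ and put $N_1=D+2nN_0$, which is bounded and effective. Each $\partial/\partial t_j$ is a section of $T_X(K_X+2nN_0)$, and hence of $T_X(-\log B)(N_1)$. Contracting $\tau$ with these vector fields gives
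\[
\tau_I\in H^0(mN_1-L).
\]
Thus $mN_1-L$ is effective and bounded, and the $\tau_I$ are bounded functions. The divisor $B$ is bounded as well, since $B\leq N_1$. Put
\[
E=B+N_0+N_1+(mN_1-L)+M.
\]
This is a bounded effective divisor whose support contains those of $B$, $K_X$, $L$, and $M$.

\textbf{Step 3.} We construct a tensor in characteristic zero. By Lemma \ref{lem:normalize}, after replacing $M$ by a fixed multiple, all the $x_j$ and $\tau_I$ are quotients of elements of $V_1$. They are therefore specializations of rational functions on $G$.

Filter $\Omega_K$ by the subspaces spanned by $dy_1,\dots,dy_j$ for $j\leq r$. The last quotient is $\Omega_{K/K_0}$, and the others are trivialized by the $dy_j$. The graded pieces of the lexicographic filtration on $\Omega_K^{\otimes m}$ are thus tensor powers of $\Omega_{K/K_0}$. Let
\[
0\neq\bar\tau\in\Omega_{K/K_0}^{\otimes m'},\qquad 0\leq m'\leq m,
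\]
be the leading term of $\tau$. Its coefficients with respect to the $dx_j$ are among the $\tau_I$. Hence $\bar\tau$ and $\bar\omega=dx_1\wedge\dots\wedge dx_d$ are specializations of rational tensors on $G$, which we denote by the same symbols.

Let $G^\circ$ be as in Lemma \ref{lem:logbounded} for $E$. We shrink it so that it avoids the hyperplane $v_0=0$, and so that $\bar\tau$ and $\bar\omega$ are regular and nowhere zero on it. By resolution of singularities over $\KK$ and Proposition \ref{prop:notbig}, there is a log model $(W,\Sigma)$ such that $W\setminus\Sigma$ is an open subset of $G^\circ$ and
\begin{equation}\label{eq:notbig}
K_W+\Gamma\text{ is not big, where }\Gamma\coloneqq\Gamma_W.
\end{equation}
By construction, every prime divisor of $W_i$ outside $\Sigma_i$ is a divisor of $X$ outside $\Supp E$, and every prime divisor of $W_i$ outside $\Gamma_i$ is a divisor of $X$ outside $B$.

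We define three divisors on $W$, all supported on $\Sigma$. Let $\bar L$ be the divisor of $\bar\tau$ as a rational section of $\Omega_W(\log\Gamma)^{\otimes m'}$, so that $\sO_W(\bar L)\subset\Omega_W(\log\Gamma)^{\otimes m'}$. Put $\bar D=\divi\bar\omega+\Gamma$. Let $\Pi$ be the pullback of the hyperplane $v_0=0$, which is big. These definitions commute with specialization for almost all $i$.

\textbf{Step 4.} The divisor $M$ is still of the form $aL+bD+\divi\varphi$, where $a>0$, $b\geq0$, and $\varphi\in K^\times$ depend on $i$. On $X$, the divisor of $\varphi$ is supported on $\Supp E$. So on $W_i$ it is supported on $\Sigma_i$.

\begin{cl}
On $W_i$, we have $a\bar L_i+b\bar D_i+\divi\varphi\geq\Pi_i$.
\end{cl}

Since $\Pi_i$ is the polar divisor of $v_0,\dots,v_\nu$, we have to show that the divisor $a\bar L_i+b\bar D_i+\divi(\varphi v_j)$ is effective for each $j$. We know that $aL+bD+\divi(\varphi v_j)\geq0$ on $X$. Let $w$ be a prime divisor of $W_i$ with local ring $\sO_w$.

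If $w\not\subset\Gamma_i$, then $w$ is a divisor of $X$ outside $B$. As $W_i$ is smooth over $K_0$, the forms $dy_j$ are part of a basis of $\Omega_{\sO_w/k}$. Hence $\coeff_w\bar L_i\geq\coeff_wL$ and $\coeff_w\bar D_i=\coeff_wD$, and the required inequality holds at $w$.

If $w\subset\Gamma_i$, then $w$ is also smooth over $K_0$, so the $dy_j$ are part of a basis of $\Omega_{\sO_w/k}(\log w)$. Let $\pi\colon Y\to X$ be a normal model on which $w$ appears. Since $\tau$ extends logarithmically and $(X,\Delta)$ is lc, we have
\[
\coeff_w\bar L_i\geq\coeff_w\pi^*L,\qquad\coeff_w\bar D_i\geq\coeff_w\pi^*(K_X+\Delta).
\]
The $\Q$-Cartier divisor $aL+b(K_X+\Delta)+\divi(\varphi v_j)$ is effective, and so is its pullback. This proves the claim.

\textbf{Step 5.} We transfer the claim to characteristic zero. Let $A$ be an ample divisor on $W$. Choose one index $i$ for which the claim holds, the components of $\Sigma$ specialize to distinct prime divisors, and all intersection numbers of these components and $A$ are preserved. We use the values of $a$, $b$, and $\varphi$ for this $i$.

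Let $\Xi$ be the divisor on $W$, supported on $\Sigma$, that specializes to $\divi\varphi$. Then $\Xi\cdot A^{d-1}=0$, and $\Xi^2\cdot A^{d-2}=0$ if $d\geq2$. By the Hodge index theorem \cite[Theorem 9.6.3]{Kle}, $\Xi$ is numerically trivial. The claim compares coefficients along $\Sigma_i$, so it gives
\[
a\bar L+b\bar D+\Xi\geq\Pi
\]
on $W$. Therefore $a\bar L+b\bar D$ is big. On the other hand,
\[
\sO_W(a\bar L+b\bar D)\subset\Omega_W(\log\Gamma)^{\otimes(am'+bd)}.
\]
The exponent is positive, because $\sO_W$ has no big invertible subsheaf when $d\geq1$. By Theorem \ref{thm:CP}, the divisor $K_W+\Gamma$ is big. This contradicts \eqref{eq:notbig}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:BSV} and Corollary \ref{cor:dlt}}

\begin{proof}[Proof of Theorem \ref{thm:BSV}]
The case $j=0$ is clear. For $1\leq j\leq n$, antisymmetrization embeds $\Omega_X^j(\log B)$ in $\Omega_X(\log B)^{\otimes j}$. So we can take $p_0(n)=\max_{1\leq j\leq n}p_0(n,j)$ and apply Theorem \ref{thm:main} with $\Delta=B$ and $\lambda=0$.
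\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dlt}]
Let $\pi\colon Y\to X$ be the given log resolution, and put $B_Y=\pi_*^{-1}B+\Exc(\pi)$. Then $K_Y+B_Y=\pi^*(K_X+B)+R$, where $R$ is effective with support $\Exc(\pi)$. A non-zero section gives an inclusion $\sO_Y(L_Y)\subset\Omega_Y(\log B_Y)^{\otimes m}$ for a divisor $L_Y$ with $\pi_*L_Y=L$. As $L$ is big, $L_Y+\lambda R$ is big for $\lambda\gg0$, and hence so is $L_Y+\lambda(K_Y+B_Y)$. By Theorem \ref{thm:main}, $K_Y+B_Y$ is big. Then its pushforward $K_X+B$ is big, contrary to the assumption.
\end{proof}

\section{Mumford vanishing}
To deduce Theorem \ref{thm:Mumford}, we need an asymptotic vanishing that holds in every characteristic.

\begin{lem}\label{lem:asymptotic}
Let $X$ be a normal projective variety of dimension at least two, and $A$ a nef and big $\Q$-Cartier $\Z$-divisor. Then $H^1(X,\sO_X(-jA))=0$ for $j\gg0$.
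\end{lem}
\begin{proof}
Let $l$ be the Cartier index of $A$. If $\dim X=2$, take a log resolution $\pi\colon Y\to X$. The Leray spectral sequence embeds $H^1(X,\sO_X(-jA))$ in $H^1(Y,\sO_Y(-\lceil j\pi^*A\rceil))$. The latter group vanishes for $j\gg0$ by Serre duality and \cite[Theorem 2.6]{Tan}, applied to each residue class of $j$ modulo $l$.

Assume that $\dim X\geq3$, and put $\sF_j=\sO_X(-jA)$. This sheaf has depth at least two at every closed point, so $R\mathcal Hom(\sF_j,\omega_X^\bullet)$ has cohomology only in degrees at most $-2$. We apply Fujita's vanishing theorem \cite{Fuj} to these cohomology sheaves for $0\leq j<l$. By Grothendieck duality, we get a very ample divisor $H$ with $H^1(X,\sF_j(-H))=0$ for all $j\geq0$. A general $S\in|H|$ is normal, and $\sF_j|_S=\sO_S(-jA|_S)$ for all $j$. Thus $H^1(X,\sF_j)$ embeds in $H^1(S,\sO_S(-jA|_S))$, and we conclude by induction on the dimension.
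\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Mumford}]
Suppose that $H^1(X,\sO_X(-A))\neq0$. By Lemma \ref{lem:asymptotic}, after replacing $A$ with $p^eA$ for some $e\geq0$, we may also assume that $H^1(X,\sO_X(-pA))=0$. Then the cokernel of the Frobenius map $\sO_X(-A)\to F_*\sO_X(-pA)$ has a non-zero global section. It is represented by local sections $g_\alpha$ of $\sO_X(-pA)$ whose differences are $p$-th powers. The forms $dg_\alpha$ therefore define one rational one-form $\tau$. If $\tau=0$, then every $g_\alpha$ is the $p$-th power of a section of $\sO_X(-A)$, which is impossible. So $\tau\neq0$.

Let $E$ be a prime divisor on a normal model $\pi\colon Y\to X$, with local equation $t$. Choose $\alpha$ such that $g_\alpha$ is a section of $\sO_X(-pA)$ at the center of $E$. Then $g_\alpha=t^cg$, where $g$ is regular along $E$ and $c=\coeff_E\lceil p\pi^*A\rceil$. Hence
\[
\tau=t^c\Bigl(cg\,\frac{dt}{t}+dg\Bigr).
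\]
If $E$ is a divisor of $X$, then $p$ divides $c$ and the first term vanishes. Thus $\tau$ is a section of $(\Omega_X^{[1]}\otimes\sO_X(-pA))^{**}$, and it extends logarithmically.

In case (1), Theorem \ref{thm:main} with $B=0$ and $L=pA$ shows that $K_X$ is big, a contradiction. In case (2), let $\pi$ be a log resolution. Then $\tau$ embeds the big invertible sheaf $\sO_Y(\lceil p\pi^*A\rceil)$ in $\Omega_Y(\log\Exc(\pi))$. By Theorem \ref{thm:main}, $K_Y+\Exc(\pi)$ is big. So $K_X$ is big, which is again a contradiction.
\end{proof}

\section{Sharpness of Theorems \ref{thm:BSV} and \ref{thm:Mumford}}\label{sec:examples}
We first check that the bound on the characteristic has to depend on the dimension.

\begin{eg}
Let $p\geq5$, and let $\overline X\subset\PP^{p-1}$ be the hypersurface $y^p=h(x_0,\dots,x_{p-2})$, where $h$ is a general form of degree $p$. By \cite{Kol}, there is a resolution $X\to\overline X$ such that $\Omega_X^{p-3}$ contains the pullback of $\sO_{\PP^{p-2}}(1)$, which is big. Since $K_{\overline X}\sim0$, we have $\kappa(X,K_X)\leq0$. Products of $X$ with curves of genus two give counterexamples to the conclusion of Theorem \ref{thm:BSV} in every dimension $n\geq p-2$. Hence, for $n\geq3$, the number $p_0(n)$ is at least the largest prime not exceeding $n+2$.
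\end{eg}

The remaining restrictions are needed however large the characteristic is.

\begin{eg}
In every characteristic $p>0$, Raynaud \cite{Ray} constructed a smooth projective surface $S$ and an ample divisor $A$ with $H^1(S,\sO_S(-A))\neq0$. By the argument in the proof of Theorem \ref{thm:Mumford}, the sheaf $\Omega_S$ contains an ample invertible sheaf $\sO_S(L)$. So the assumption on the Kodaira dimension cannot be removed from either theorem.

Now let $C$ be an elliptic curve with a point $c$, and put $X=S\times C$. Then $\kappa(X,K_X)<3$. The subsheaf $\pr_1^*\sO_S(L)\subset\Omega_X$ has Iitaka dimension two, so bigness cannot be replaced by $\kappa(X,L)>j$ in Theorem \ref{thm:BSV}. Moreover, $A'=\pr_1^*A+\pr_2^*c$ is ample, and $H^2(X,\sO_X(-A'))\neq0$ by the K\"unneth formula. Thus Theorem \ref{thm:Mumford} does not extend to the second cohomology group.
\end{eg}

\end{document}
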